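\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cI}{\mathcal I}
\newcommand{\ind}{\mathbf 1}
\newcommand{\tn}{\widetilde\nabla}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\numberwithin{equation}{section}

\begin{document}

\title[Davey--Stewartson system]{Large data global well-posedness and scattering for the
Davey--Stewartson system of gravity waves in $L^2(\R^2)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the hyperbolic--elliptic Davey--Stewartson system. It governs the envelope of a train
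of gravity waves in finite depth, and it is the narrow-band limit of the finite depth Dysthe
equation. We prove that, whatever the depth, every datum in the critical space $L^2(\R^2)$
generates a global solution which scatters. For large data this was known for the integrable
choice of the coefficients, by inverse scattering. Our proof combines concentration compactness,
a long-time Strichartz estimate based on the mass flux in null coordinates, and an interaction
Morawetz inequality in which the mean flow has a favorable sign.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The model and its physical origin}

Consider gravity waves of small steepness and carrier wave number $k_0$, travelling in the $X$
direction on water of depth $h$. At leading order, the envelope $\psi$ is coupled to the induced
mean flow through the system of Davey and Stewartson \cite{DS} (see also \cite{AS} and
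\cite[Chapter 8]{La}). In the frame moving with the group velocity, and in suitable units, it reads
\begin{equation}\label{DS}
\begin{cases}
i\partial_t\psi-\partial_X^2\psi+\partial_Y^2\psi=\beta|\psi|^2\psi+\gamma\,Q\psi,\\
(\alpha\partial_X^2+\partial_Y^2)Q=\partial_Y^2|\psi|^2 .
\end{cases}
\end{equation}
For every finite depth one has $\alpha>0$ and $\gamma>0$. The coefficient $\beta$ changes sign
at $k_0h\approx1.363$.

The Dysthe equation carries the modulation expansion one order further. Mosincat, Pilod and Saut
\cite{MPS} studied it for small data in $L^2(\R^2)$, in finite and infinite depth, and asked
whether large solutions can blow up. In the moving frame, their finite depth equation is
\[
i\partial_t\psi-\frac{\omega_0}{8k_0^2}\partial_X^2\psi+\frac{\omega_0}{4k_0^2}\partial_Y^2\psi
=\frac{\omega_0k_0}2\,\psi\Big(k_0-\frac{D_X^2}{|D|}\coth(h|D|)\Big)|\psi|^2+\cdots,
\]
where the dots stand for third-order dispersion and local cubic terms with one derivative.
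If we insert $\varepsilon\psi(\varepsilon^2t,\varepsilon X,\varepsilon Y)$ and let
$\varepsilon\to0$, we formally obtain \eqref{DS}, again with $\alpha,\gamma>0$. This scaling
preserves the $L^2$ norm. Thus the physically relevant large data for the Dysthe equation lead to
the large data problem for \eqref{DS}. That is the problem solved here.

\subsection{Statement of the main result and comments}

Ghidaglia and Saut \cite{GS1} proved that \eqref{DS} is locally well-posed in $L^2(\R^2)$, and
globally well-posed for small data. The quadratic part of the energy is indefinite, so the energy
does not control large solutions.

When $\alpha=1$ and $\gamma=-2\beta$, \eqref{DS} is the integrable DS II equation. In the
defocusing case $\gamma>0$, inverse scattering yields large global solutions. See Perry \cite{Pe},
and Nachman, Regev and Tataru \cite{NRT}, who obtained global well-posedness and scattering in all
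of $L^2$. For water waves these coefficients occur only in the limit $k_0h\to0$. For the other
coefficients with $\gamma>0$ we know of no large data theorem. The available information includes
non-existence results for travelling waves \cite{GS2} and the simulations of Klein and Saut
\cite{KS}. Mass-critical equations with \emph{elliptic} dispersion are much better understood:
see Dodson \cite{D1,D2}, Rosenzweig \cite{Ro} for the elliptic--elliptic Davey--Stewartson
system, and the recent preprints \cite{MMRZ,Wa}.

\begin{theorem}\label{main}
Let $\alpha>0$, $\gamma>0$ and $\beta\in\R$. For every $\psi_0\in L^2(\R^2)$, the system
\eqref{DS} has a unique solution $\psi\in C(\R:L^2(\R^2))\cap L^4(\R^3)$ with $\psi(0)=\psi_0$.
It satisfies
\[
\|\psi\|_{L^4(\R^3)}\le C\big(\|\psi_0\|_{L^2}\big)
\]
for a nondecreasing function $C$, and there are $\psi_\pm\in L^2(\R^2)$ such that
\[
\psi(t)-e^{it(\partial_Y^2-\partial_X^2)}\psi_\pm\to0\quad\text{in }L^2(\R^2)
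\quad\text{as }t\to\pm\infty .
\]
The flow map is real-analytic. If $\psi_0\in H^s(\R^2)$ with $s>0$, then $\psi$ is bounded in
$H^s(\R^2)$ and scatters there.
\end{theorem}

\begin{remark}
The theorem covers gravity waves in every finite depth. It also gives a proof of large data
scattering for defocusing DS II which does not use integrability.
\end{remark}

\begin{remark}
The sign condition on $\gamma$ cannot be removed. For $\alpha=1$ and $\gamma=-2\beta<0$, Ozawa
\cite{Oz} constructed an $L^2$ solution which blows up in finite time.
\end{remark}

Let us describe the proof. If the theorem fails, there is a counterexample of minimal mass, as in
\cite{TVZ}. The linear group is invariant under two independent dilations, and both appear in the
refined Strichartz inequality of \cite{RV,DMPS}. When their ratio degenerates, the mean flow
becomes local and one is left with the hyperbolic cubic Schr\"odinger equation. So we need large
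data bounds for that equation as an auxiliary step. They are conjectured in \cite{DMPS} (see also
\cite{To,SW}). Having no published proof to quote, we give one in Section~\ref{sec:local}. It uses
a half-plane estimate in the spirit of the two-time estimates of \cite{KPV}, and analytic
smoothing as in \cite{HS}.

That argument does not apply to \eqref{DS}, because the mean flow does not respect half-planes.
We use instead the virial identity with weight $X^2+Y^2$. The local term drops out of it, and the
mean flow contributes with the sign of $\gamma$. Identities of this type underlie \cite{GS2}.
We localize its two-particle version in space and frequency, following the scheme of Dodson
\cite{D2} and the algebra of Planchon and Vega \cite{PV}.

The frequency localization requires a long-time Strichartz estimate, a notion due to Dodson,
whose proof in two dimensions \cite{D1} is delicate. Our proof is short. In null coordinates the
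linear flow is a one-dimensional transport, and a functional of Bony's type \cite{Bo} shows that
fast waves cross the slow part of the solution only once. Its bound involves the mass exchanged
between slow and fast waves, and not the length of the time interval.

Section~\ref{sec:prelim} contains the change of variables, the local theory and the construction
of minimal solutions. The Strichartz estimates are proved in Section~\ref{sec:str}, and
Theorem~\ref{main} in Section~\ref{sec:proof}. Section~\ref{sec:final} lists some open questions.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

We write $z=(x,y)$, $\zeta=(\xi,\eta)$ for the dual variable, and $D=-i\partial$. For functions of
$(t,z)$, $\|\cdot\|_p$ is the space-time $L^p$ norm over the time interval in question. The
\emph{spectrum} of a function is the set of frequencies $\xi$ in the support of its Fourier
transform in $x$. Fix a smooth even function $\varphi$ with
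$\ind_{[-1,1]}\le\varphi\le\ind_{[-2,2]}$, and set
\[
P_{\le R}=\varphi(D_x/R),\qquad P_{>R}=1-P_{\le R},\qquad f_\pm=\ind_{\pm D_x>0}f .
\]
Once a solution is fixed, $M=\|u(t)\|_{L^2}^2$ is its mass, and implicit constants may depend on
that solution.

\subsection{Linear transformation}

In the coordinates $x=(Y+X)/2$, $y=(Y-X)/2$, the system \eqref{DS} becomes
\begin{equation}\label{eq}
\cL u:=i\partial_tu+\partial_x\partial_yu=F(u):=u\,a(D)|u|^2,\qquad
a(\xi,\eta)=\beta+\frac{\gamma(\xi+\eta)^2}{(\xi+\eta)^2+\alpha(\xi-\eta)^2}.
\end{equation}
From now on we also allow $\gamma=0$, in which case $a$ is constant. The sign of $\gamma$ is used
only through
\begin{equation}\label{sign}
(\eta\partial_\xi+\xi\partial_\eta)a
=\frac{4\alpha\gamma(\xi^2-\eta^2)^2}{((\xi+\eta)^2+\alpha(\xi-\eta)^2)^2}\ge0 .
\end{equation}
Let $a_0=a(1,0)=a(0,1)$. The rational function $a(1,\eta)-a_0$ has no real pole and vanishes at
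infinity. It is therefore the Fourier transform of a bounded, exponentially decaying function
$\mathsf k$. For $\xi\neq0$, with $\mathsf k_\xi(y)=|\xi|\mathsf k(\xi y)$, we get
\begin{equation}\label{kernel}
a(\xi,D_y)=a_0+\mathsf k_\xi*,\qquad
\|\mathsf k_\xi\|_{L^1}+\|y\,\mathsf k_\xi\|_{L^\infty}\lesssim1 .
\end{equation}

Equation \eqref{eq} is invariant under translations, $u\mapsto\bar u(-t)$, $z\mapsto-z$,
$x\leftrightarrow y$, and the Galilean transformations
\[
G_vu(t,x,y)=e^{-ivy}u(t,x+vt,y).
\]
For $z_0=(x_0,y_0)$ and $\zeta_0=(\xi_0,\eta_0)$ in $\R^2$, and $\lambda_1,\lambda_2>0$, put
\[
\Gamma f(z)=(\lambda_1\lambda_2)^{-1/2}e^{iz\cdot\zeta_0}
f\Big(\frac{x-x_0}{\lambda_1},\frac{y-y_0}{\lambda_2}\Big).
\]
The solution with datum $\Gamma f$ is a transform of the solution with datum $f$ for the
\emph{rescaled symbol} $a(\xi/\lambda_1,\eta/\lambda_2)$. Time is dilated by $\lambda_1\lambda_2$,
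and the mass and the $L^4$ norm are unchanged. We call $\Gamma$ \emph{admissible} if
$\lambda_1=\lambda_2$ or if $a$ is constant. Note that $\Gamma_nf\rightharpoonup0$ whenever the
parameters of $\Gamma_n$ leave every compact subset of $\R^4\times(0,\infty)^2$.

\subsection{Function spaces and local theory}

Let $S(t)=e^{it\partial_x\partial_y}$. For $u\in C(I:L^2)$, set
\[
\|u\|_{E(I)}=\|u\|_{L^\infty_tL^2}+\|u\|_4,\qquad
\|u\|_{X(I)}=\|u\|_{L^\infty_tL^2}+\|\cL u\|_{4/3}.
\]
The Strichartz estimates read
$\|u\|_{E}\lesssim\|u\|_X\lesssim\|u(t_*)\|_{L^2}+\|\cL u\|_{4/3}$ for $t_*\in I$. Solutions are
understood to belong to $X$ on compact intervals. Since
$\|F(u)-F(v)\|_{4/3}\lesssim(\|u\|_4+\|v\|_4)^2\|u-v\|_4$, the contraction principle gives the
following standard facts (see \cite{GS1,TVZ}).

\begin{lemma}\label{lwp}
Each $L^2$ datum, prescribed at a finite time or as a scattering state, generates a unique maximal
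solution. The mass is conserved, the flow map is real-analytic, and small data give global
solutions with small $L^4$ norm. A solution with finite $L^4$ norm in one time direction is global
and scatters in that direction; this holds in $H^s$, $s\ge0$, if the datum is in $H^s$.

Moreover, if $\|v\|_{E(I)}\le B$ and
$\delta=\|u(t_*)-v(t_*)\|_{L^2}+\|\cL v-F(v)\|_{4/3}\le\delta_0(B)$, then the solution $u$ exists
on $I$ and $\|u-v\|_{X(I)}\le C(B)\delta$. These constants depend on $a$ only through
$\|a\|_{L^\infty}$.
\end{lemma}

We refer to the last statement as \emph{stability}. Let $M_c>0$ be the supremum of the numbers $m$
such that the solutions of mass at most $m$ are uniformly bounded in $L^4$. By Lemma~\ref{lwp},
Theorem~\ref{main} amounts to $M_c=\infty$.

\subsection{Minimal solutions}

\begin{definition}
A maximal solution on $(T_-,T_+)\ni0$ is \emph{almost periodic} if its $L^4$ norm is infinite on
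both $(T_-,0]$ and $[0,T_+)$, and if $u(t)=\Gamma(t)f(t)$ with $\Gamma(t)$ admissible and $f(t)$ in
a fixed compact subset of $L^2$.
\end{definition}

\begin{proposition}\label{minimal}
Assume that $M_c<\infty$. If $a$ is not constant, assume also that the critical mass for the
constant symbol $a_0$ is infinite. Then \eqref{eq} has an almost periodic solution.
\end{proposition}

\begin{proof}
We use the refined Strichartz inequality \cite[Proposition 9]{DMPS} (see also \cite{RV}): for some
$\sigma\in(0,1)$,
\begin{equation}\label{refined}
\|S(t)f\|_4\lesssim
\Big(\sup_{\mathcal R}|\mathcal R|^{-1/2}\|S(t)P_{\mathcal R}f\|_\infty\Big)^\sigma
\|f\|_{L^2}^{1-\sigma}.
\end{equation}
Here $\mathcal R$ runs over the rectangles with sides parallel to the axes, and the symbol of
$P_{\mathcal R}$ is a fixed bump function, translated and dilated to fit $\mathcal R$.

Let $u_n$ be solutions whose masses have upper limit at most $M_c$, and whose $L^4$ norms tend to
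infinity on both sides of $t=0$. We claim that a subsequence of $\Gamma_n^{-1}u_n(0)$ converges in
$L^2$, for some admissible $\Gamma_n$.

By stability, $\|S(t)u_n(0)\|_4\gtrsim1$. Use \eqref{refined}, apply a transformation
$\Gamma_n^{-1}$ which need not be admissible, and translate time. Along a subsequence, $u_n$ now
solves the equation with a rescaled symbol $a_n$, its initial time is
$\tau_n\to\tau\in[-\infty,\infty]$, and
\[
u_n(\tau_n)=S(\tau_n)(f+r_n),\qquad f\ne0,\qquad r_n\rightharpoonup0 .
\]
We may assume that $a_n\to a_\infty$ almost everywhere. The limit is a rescaled symbol if the ratio
of the two dilations converges in $(0,\infty)$, and is $a_0$ if it tends to $0$ or $\infty$.
Write $F_n,F_\infty$ for the corresponding nonlinearities. Let $v$ solve $\cL v=F_\infty(v)$ with
$v(\tau_n)-S(\tau_n)f\to0$. Let $w_n$ solve $\cL w_n=F_n(w_n)$ with $w_n(\tau_n)=S(\tau_n)r_n$.
Since $\limsup\|r_n\|_{L^2}^2<M_c$, the $w_n$ are bounded in $X(\R)$.

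Local smoothing \cite[Lemma 5]{DMPS}, the Christ--Kiselev lemma \cite{CK} and the equation show
that $(w_n)$ is precompact in $L^2_{\rm loc}(\R^3)$. If $w$ is a limit, then
$a_n(D)|w_n|^2\rightharpoonup a_\infty(D)|w|^2$ in $L^2$, and so
$F_n(w_n)\rightharpoonup F_\infty(w)$ in $L^{4/3}$. Hence
$w=-i\int_\tau^tS(t-s)F_\infty(w)\,ds$, which forces $w=0$. Now
\begin{align*}
F_n(v+w_n)-F_\infty(v)-F_n(w_n)={}&v\,(a_n-a_\infty)(D)|v|^2+2(v+w_n)\,a_n(D)\re(v\bar w_n)\\
&+w_n\,a_n(D)|v|^2+v\,a_n(D)|w_n|^2 .
\end{align*}
On any interval where $v\in L^4$, this tends to $0$ in $L^{4/3}$. For the first three terms, use
the strong convergence of $a_n(D)$ on $L^2$, and approximate $v$ and $a_\infty(D)|v|^2$ by
functions in $C_c(\R^3)$. In the last term we may also take $v\in C_c(\R^3)$. The part of $|w_n|^2$
in $[-\ell,\ell]^2$ tends to $0$ in $L^{4/3}$ locally in time, and the $a_n(D)$ are uniformly
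bounded on $L^{4/3}$. The parts in $|x|>\ell$ and $|y|>\ell$ contribute $O(\ell^{-1/2})$ in
$L^2(\operatorname{supp}v)$. This follows from Plancherel's theorem in the other variable and the
pointwise bound in \eqref{kernel}, which is invariant under rescaling.

By stability, $v$ can be uniformly bounded in $L^4$ neither on $[\tau_n,\infty)$ nor on
$(-\infty,\tau_n]$. So $\tau$ is finite and $v$ has infinite $L^4$ norm. If $a$ is not constant,
our assumption shows that the ratio of the dilations converges in $(0,\infty)$, and we can absorb
it into the limit. In all cases $\|f\|_{L^2}^2\ge M_c$, so that $r_n\to0$. This proves the claim.

Apply the claim to solutions furnished by the definition of $M_c$, with the time origin chosen so
as to split a large $L^4$ norm evenly. By stability, the limiting datum generates a solution $u$ of
mass $M_c$ with infinite $L^4$ norm in both directions. Choose an admissible $\Gamma(t)$ for which
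$|\langle\Gamma(t)^{-1}u(t),e^{-|z|^2}\rangle|$ is at least half of its supremum. For any sequence
of times $s_n$, the claim gives $u(s_n)=\Gamma_n(f+o(1))$ along a subsequence. Our choice prevents
$\Gamma(s_n)^{-1}\Gamma_nf$ from tending weakly to $0$, so the parameters of
$\Gamma(s_n)^{-1}\Gamma_n$ stay in a compact set. Hence $\{\Gamma(t)^{-1}u(t)\}$ is precompact.
\end{proof}

For an almost periodic solution, define $t_k$, $k\in\mathbb Z$, by $t_0=0$ and
$\|u\|_{L^4(I_k\times\R^2)}=1$, where $I_k=[t_k,t_{k+1}]$.

\begin{lemma}\label{constancy}
Normalize $u|_{I_k}$ by the symmetry which sends $t_k$ to $0$ and $u(t_k)$ to $f(t_k)$. The
resulting functions, extended by zero, form a precompact set in $L^4(\R^3)$. Their values form a
precompact set in $L^2(\R^2)$, and their parameters stay in a compact set. In particular,
\[
|I_k|\sim\lambda_1(t_k)\lambda_2(t_k),\qquad\lambda_i(t)\sim\lambda_i(t_k)\quad\text{for }t\in I_k .
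\]
\end{lemma}

\begin{proof}
By stability, every datum in the closure of $\{f(t)\}$ generates a solution with infinite $L^4$
norm in both directions. The time at which this norm reaches $1$, and the solution up to that
time, depend continuously on the datum. This gives the first two statements and the bound for
$|I_k|$. Finally, the transformations which map a point of one compact subset of
$L^2\setminus\{0\}$ into another such subset have parameters in a compact set.
\end{proof}

\section{Linear and bilinear Strichartz estimates}\label{sec:str}

\subsection{A linear estimate in a half-plane}

Let $\Pi_\pm=\ind_{\pm D_y>0}$, and let $\ind_b$ be the indicator function of $\{x>b\}$. On an
interval $[t',t'']$, set
\[
\mathcal DG(t)=-i\int_{t'}^t\Pi_-S(t-s)G(s)\,ds+i\int_t^{t''}\Pi_+S(t-s)G(s)\,ds .
\]
Then $\|\mathcal DG\|_E\lesssim\|G\|_{4/3}$. After a Fourier transform in $y$, $S(\tau)$ acts by
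$f(x,\eta)\mapsto f(x-\tau\eta,\eta)$. We write Duhamel's formula from $t'$ for $\Pi_-u$, and from
$t''$ for $\Pi_+u$. Only $\tau\eta\le0$ occurs, and therefore
\begin{equation}\label{volterra}
\ind_bu=\ind_b\big[\Pi_-S(t-t')\ind_bu(t')+\Pi_+S(t-t'')\ind_bu(t'')+\mathcal D\ind_b\cL u\big].
\end{equation}

\begin{lemma}\label{half}
Let $a$ be constant. There is $\epsilon_0>0$ with the following property. Let $u$ be a solution on
$[t',t'']$, let $\ell$ be affine, and let $\Omega$ be $\{x>\ell(t)\}$ or $\{x<\ell(t)\}$. If
$\|\ind_\Omega u(t)\|_{L^2}\le\epsilon\le\epsilon_0$ for $t=t'$ and $t=t''$, then
$\|\ind_\Omega u\|_{E}\lesssim\epsilon$.
\end{lemma}

\begin{proof}
By symmetry we may take $\Omega=\{x>0\}$. Since $\ind_bF(u)=F(\ind_bu)$, \eqref{volterra} gives
$\|\ind_bu\|_E\lesssim\epsilon+\|\ind_bu\|_4^3$ for $b\ge0$. The norm $\|\ind_bu\|_4$ is continuous
in $b$ and vanishes as $b\to\infty$. We conclude by a continuity argument.
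\end{proof}

\subsection{Bilinear estimates}

We return to general $a$. For $f\in X(J)$, put
\[
n_f=\int|f|^2dx,\qquad s_f=2\im\int\bar f\,\cL f\,dx,\qquad
\cM(f)=\|f\|_{L^\infty_tL^2}^2+\|s_f\|_{L^1_{t,y}},
\]
and $Y(f)=\|f\|_4+(\cM(f_+)+\cM(f_-))^{1/2}$. Both $\cM(f)^{1/2}$ and $Y(f)$ are $O(\|f\|_X)$.

\begin{lemma}\label{flux}
Let $l,h\in X(J)$ have spectra in $\{|\xi|\le2r\}$ and $\{|\xi|\ge R\}$, where $R\ge4r$. Then
\[
\int_J\int_\R n_hn_l\,dy\,dt\lesssim R^{-1}\cM(l)\,Y(h)^2 .
\]
\end{lemma}

\begin{proof}
By mollification we may assume that both functions are smooth. As $n_h=n_{h_+}+n_{h_-}$, we treat
$h=h_+$, the other case being the same with reversed signs. We have
$\partial_tn_f+\partial_yq_f=s_f$, where $q_f=\im\int\bar f\partial_xf\,dx$. By Plancherel's
theorem, $q_h\ge Rn_h$ and $|q_l|\le2rn_l$. It remains to integrate in time the identity
\[
\frac d{dt}\iint_{y>y'}n_h(y)n_l(y')
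=\int(q_hn_l-n_hq_l)\,dy+\iint_{y>y'}\big(s_h(y)n_l(y')+n_h(y)s_l(y')\big).\qedhere
\]
\end{proof}

For a solution $u$ on $J$, write $\cM_J(R)=\cM(P_{\le R}u)$ and $Y_J(R)=Y(P_{>R}u)$. With
$l=P_{\le r}u$, define a weight independent of $x$ by
\[
W_r(t,y)=r\,n_l+\int_{|\xi|\le5r}|\mathsf k_\xi|*n_l\,d\xi .
\]
Fourier inversion in $x$ and \eqref{kernel} give
\begin{equation}\label{pointwise}
|f|+|a(D)f|\lesssim W_r\qquad
\text{if $f$ has spectrum in $[-5r,5r]$ and }\|f\|_{L^1_x}\le n_l .
\end{equation}
This applies in particular to $f=|l|^2$. Lemma~\ref{flux}, applied to the translates of $l$, gives
\begin{equation}\label{smoothing}
\|W_r^{1/2}h\|_2^2\lesssim\frac rR\,\cM_J(r)\,Y(h)^2\qquad
\text{if $h$ has spectrum in }\{|\xi|\ge R\},\ R\ge4r .
\end{equation}

Given a constant $C_0$, we say that $J$ is \emph{$(r,\epsilon)$-good} if $\cM_J(R)\le C_0$ and
$Y_J(R)\le\epsilon$ for all $R\ge r$. An \emph{average} is a function $\nu*u$, where $\nu$ is a
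complex measure on $\R^2$ of total variation $O(1)$.

\begin{lemma}\label{quad}
Let $J$ be $(r,\epsilon)$-good, with $\epsilon\le1$. Let $h$ be an average with spectrum in
$\{|\xi|\ge128r\}$.

\noindent\textup{(i)} For every average $f$, we have $\|h\|_E+\|hf\|_2\lesssim\epsilon$.

\noindent\textup{(ii)} Let $g(t,z)$ satisfy $|g|\le1$ and have spectrum in $[-r,r]$. If one of
$f_1,\dots,f_4$ is $h$ or $h_\pm$, and the others are averages, then
\[
\Big|\int_J\int_{\R^2}g\,f_1\bar f_2\;a(D)(f_3\bar f_4)\,dz\,dt\Big|\lesssim\epsilon^2 .
\]
\end{lemma}

\begin{proof}
Call \emph{$R$-high} any function $P_{>R}f$ or $(P_{>R}f)_\pm$, where $f$ is an average. Then $h$
and $h_\pm$ are $16r$-high, and $16r$-high functions are $4r$-high.

We prove (i) for every $4r$-high function $h$. The bound in $E$ is clear. Split
$f=P_{\le r}f+P_{>r}f$. For the first part, use \eqref{pointwise}, \eqref{smoothing} and
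Minkowski's inequality. For the second, use H\"older's inequality.

For (ii), split the three averages by $P_{\le16r}+P_{>16r}$. The term with three low parts
vanishes, since $3\cdot32r+r<128r$. Every other term consists of two $16r$-high factors $h_1,h_2$
and two averages. If $h_1$ and $h_2$ belong to different pairs $(f_1,f_2)$, $(f_3,f_4)$, we apply
(i) twice. If they form one pair, we split the two factors of the other pair by
$P_{\le4r}+P_{>4r}$. The terms containing $P_{>4r}$ are $O(\epsilon^3)$ by (i). In the remaining
term we let the symmetric operator $a(D)$ act on the low pair, together with $g$ if it accompanies
that pair. As in \eqref{pointwise}, the result is bounded by translates of $W_{4r}$, integrated
against a finite measure. So this term is $O(\epsilon^2)$ by \eqref{smoothing}.
\end{proof}

\subsection{A long-time Strichartz estimate}

In this subsection, $u$ is any nonzero solution, and the $I_k=[t_k,t_{k+1}]$ are consecutive
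intervals on which its $L^4$ norms are uniformly bounded. We assume that there are $\xi_k\in\R$ and
$N_k>0$ such that
\begin{equation}\label{tight}
\lim_{\Lambda\to\infty}\ \sup_k\big\|\ind_{|D_x-\xi_k|>\Lambda N_k}u(t_k)\big\|_{L^2}=0 .
\end{equation}
In the Galilean frame where $\xi_k=0$, stability shows that
$\|u-u(\cdot,\cdot+x',\cdot)\|_{X(I_k)}\to0$ as $N_kx'\to0$, uniformly in $k$. Integrating against
the kernel of $P_{\le R}$, we get in that frame
\begin{equation}\label{unit}
\|P_{>\Lambda N_k}u\|_{X(I_k)}\to0\quad\text{as }\Lambda\to\infty,\quad\text{uniformly in }k .
\end{equation}
Comparing \eqref{tight} and \eqref{unit} at time $t_{k+1}$, we obtain
\begin{equation}\label{drift}
|\xi_{k+1}-\xi_k|\lesssim N_k+N_{k+1}.
\end{equation}

A \emph{block} $J$ is a finite union of consecutive intervals $I_k$. We put
$K(J)=\sum_{I_k\subset J}N_k$. A \emph{frame of $J$} is a Galilean frame in which $\xi_k=0$ for
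some $I_k\subset J$. We fix $C_0\ge M+1$ such that $\cM_{I_k}(R)\le C_0$ for all $k$ and $R$, in
every frame.

\begin{proposition}\label{long}
For every $\delta>0$ there is $C_\delta$ such that each block $J$ is $(C_\delta K(J),\delta)$-good
in each of its frames. Moreover,
\begin{equation}\label{recursion}
Y_J(8R)\le C\inf_{t\in J}\|P_{>8R}u(t)\|_{L^2}+\delta\,Y_J(R)\qquad\text{for }R\ge C_\delta K(J).
\end{equation}
\end{proposition}

\begin{proof}
Let $A$ be large, let $\epsilon=A^{-2}$, and let $\kappa$ be small depending on $A$. Implicit
constants will not depend on $A$ or $\kappa$. We prove, by induction on the number of its
intervals, that $J$ is $(K/\kappa,\epsilon)$-good, where $K=K(J)$.

\smallskip\noindent\textbf{Step 1}: \emph{rough bounds.}
Put $r=K/(\kappa A)$. Divide $J$ into $O(A)$ blocks $J'$, each of which is a single interval or
satisfies $K(J')\le K/A$. Each $J'$ is $(r,\epsilon)$-good in its own frames. For a single interval
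this follows from \eqref{unit}, since $N_k\le\kappa Ar$. For the other blocks it is the induction
hypothesis. By \eqref{drift}, the frames of $J'$ and $J$ differ by $O(K)\le r$.

We work in a frame of $J$, and let $R\ge R_0:=256r$. Since $\bar uF(u)$ is real,
\[
s_{P_{\le R}u}=2\im\int\overline{(P_{\le R}^2-1)u}\;F(u)\,dx,\qquad
s_{(P_{>R}u)_\pm}=2\im\int\overline{(P_{>R}^2u)_\pm}\;F(u)\,dx .
\]
Lemma~\ref{quad}(ii), with $g=g(t,y)$, shows that these functions are $O(\epsilon^2)$ in
$L^1(J'\times\R)$. We sum over $J'$ and also use Lemma~\ref{quad}(i). With
$\epsilon'=A^{1/2}\epsilon$, this gives
\begin{equation}\label{rough}
\cM_J(R)\le M+CA\epsilon^2\le C_0,\qquad
Y_J(R)+\|u\,P_{>R}u\|_2\lesssim\epsilon'\qquad(R\ge R_0).
\end{equation}
The point is that the first bound does not grow with the number of blocks $J'$.

\smallskip\noindent\textbf{Step 2}: \emph{a linear estimate.}
Let $W=W_{R_0}$. Suppose that $H\in X(J)$ has spectrum in $\{|\xi|\ge4R_0\}$, and that
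$\cL H=G_1+W^{1/2}G_2$. Then
\begin{equation}\label{linear}
Y(H)\lesssim\inf_{t\in J}\|H(t)\|_{L^2}+\|G_1\|_{4/3}+\|G_2\|_2 .
\end{equation}
Indeed, \eqref{smoothing} and \eqref{rough} give
$\|W^{1/2}S(t)\ind_{|D_x|\ge4R_0}f\|_2\lesssim\|f\|_{L^2}$. The dual estimate, the Strichartz
estimates and the Christ--Kiselev lemma bound $\|H\|_E$ by the right side of \eqref{linear}. Next,
$W$ commutes with functions of $D_x$, so that
\[
\cM(H_\pm)\lesssim\|H\|_E^2+\|H\|_4\|G_1\|_{4/3}+\|W^{1/2}H\|_2\|G_2\|_2 .
\]
Since $\|W^{1/2}H\|_2\lesssim Y(H)<\infty$, \eqref{linear} follows.

\smallskip\noindent\textbf{Step 3}: \emph{improvement.}
Let $R\ge4R_0$, $\theta=(R_0/R)^{1/2}$, $h=P_{>R}u$ and $l=P_{\le R_0}u$. The spectrum of $F(u-h)$
lies in $[-6R,6R]$, and hence
\[
\cL P_{>8R}u=P_{>8R}\big[h\,a(D)|u|^2+(u-h)\,a(D)(|u|^2-|u-h|^2)\big].
\]
By \eqref{pointwise}, $|l|^2+|a(D)|l|^2|\lesssim W$. By \eqref{smoothing} and \eqref{rough},
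\begin{gather*}
\big\||u|^2-|l|^2\big\|_2+\|u-h-l\|_4\lesssim\epsilon',\qquad
\|W^{1/2}h\|_2\lesssim\theta\,Y_J(R),\\
\big\||u|^2-|u-h|^2\big\|_2\lesssim(\theta+\epsilon')Y_J(R).
\end{gather*}
So the bracket has the form $G_1+W^{1/2}G_2$, with
$\|G_1\|_{4/3}+\|G_2\|_2\lesssim(\theta+\epsilon')Y_J(R)$. For $R\ge Ar/64$ we have
$\theta+\epsilon'\lesssim A^{-1/2}$, and \eqref{linear} yields
\[
Y_J(8R)\lesssim\inf_{t\in J}\|P_{>8R}u(t)\|_{L^2}+A^{-1/2}Y_J(R).
\]
We apply this twice, and use \eqref{tight} and \eqref{rough}. For $R\ge Ar=K/\kappa$ we find
\[
Y_J(R)\le o_{\kappa\to0}(1)+CA^{-1/2}\epsilon\le\epsilon .
\]
This closes the induction. The proposition follows by taking $A$ large in terms of $\delta$.
\end{proof}

\begin{corollary}\label{cascade}
Suppose that the $I_k$ are defined for all $k\ge j$, and that $K_j=\sum_{k\ge j}N_k<\infty$. Then
$\xi_k$ has a limit $\xi_\infty$, and
\[
\|(D_x-\xi_\infty)^pu\|_{E(I_j)}\lesssim_pK_j^p\qquad\text{for every }p\in\mathbb N .
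\]
The same holds backward in time.
\end{corollary}

\begin{proof}
By \eqref{drift}, the limit exists and $|\xi_k-\xi_j|\lesssim K_j$ for $k\ge j$. Take $\xi_j=0$ and
$J=I_j\cup\dots\cup I_n$. Since $N_n\to0$, \eqref{tight} gives $\|P_{>R}u(t_n)\|_{L^2}\to0$ for
$R\gg K_j$. Iterating \eqref{recursion} and letting $n\to\infty$, we get
$\|P_{>8^iC_\delta K_j}u\|_{E(I_j)}\lesssim\delta^i$. Take $\delta=8^{-p-1}$ and sum over $i$.
\end{proof}

\section{Proof of the main result}\label{sec:proof}

\subsection{The degenerate profiles}\label{sec:local}

Here we verify the second hypothesis of Proposition~\ref{minimal}. Throughout this subsection, $a$
is constant.

\begin{proposition}\label{local}
If $a$ is constant, then $M_c=\infty$.
\end{proposition}

The proof relies on two lemmas.

\begin{lemma}\label{liouville}
Let $u$ be a solution on $[0,T)$, $T\le\infty$, with $e^{\mu|y|}u(0)\in L^2$ for some $\mu>0$.
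Assume that $\|u(\tau_n)\|_{L^2(x>c(1+\tau_n))}\to0$ for some $c$ and some sequence
$\tau_n\uparrow T$. Then $u=0$.
\end{lemma}

\begin{proof}
Take $b\ge c$ so large that $\epsilon_b=\|\ind_bu(0)\|_{L^2}$ is small. Let $\mathcal D$ correspond
to the interval $[0,T)$. For every $v\in\R$, the equation
\begin{equation}\label{fixed}
w=\ind_b\big[\Pi_-S(t)\ind_be^{-ivy}u(0)+\mathcal DF(w)\big]
\end{equation}
has a unique small solution $w_v\in L^4([0,T)\times\R^2)$, and $\|w_v\|_4\lesssim\epsilon_b$. The
map $v\mapsto e^{-ivy}u(0)\in L^2$ is real-analytic. By the implicit function theorem, so is
$v\mapsto w_v$. By Lemma~\ref{lwp}, so is $v\mapsto G_vu\in L^4([0,T']\times\R^2)$ for each $T'<T$.

If $v\ge c$, then $\ind_bG_vu(\tau_n)\to0$ in $L^2$. Apply Lemma~\ref{half} and \eqref{volterra} on
$[0,\tau_n]$, and let $n\to\infty$. We find that $\ind_bG_vu$ is a small solution of \eqref{fixed}.
Thus $\ind_bG_vu=w_v$ for $v\ge c$, and by analyticity for all real $v$. This means that
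$\|u\|_{L^4(x>b+vt)}\lesssim\epsilon_b$ for all $v$. Let $v\to-\infty$, and then $b\to\infty$.
\end{proof}

The \emph{chord} of a function on an interval is the affine function which agrees with it at the
two endpoints.

\begin{lemma}\label{convex}
Let $u$ be almost periodic. There is $n$ such that, for $i=1,2$ and all $k$, $\lambda_i(t_k)$ is at
most half of the value at $t_k$ of the chord of $\lambda_i$ on $[t_{k-n},t_{k+n}]$.
\end{lemma}

\begin{proof}
We show that every large $n$ works for $i=1$; the case $i=2$ is symmetric. Fix
$\epsilon\ll\min(\epsilon_0,1,M^{1/2})$. By compactness, there are $c,C>0$ such that for all $t$,
$b$ and $\Omega\subset\R^2$,
\begin{gather}
\|u(t)\|_{L^2(|x-x_0(t)|>C\lambda_1(t))}\le\epsilon/2,\qquad
\|u(t)\|_{L^2(b<x<b+c\lambda_1(t))}\le\epsilon/2,\label{k1}\\
\|u(t)\|_{L^2(\Omega)}\ge\epsilon/2\ \Longrightarrow\
\|u(t)\|_{L^4(\Omega)}^4\ge c/(\lambda_1(t)\lambda_2(t)).\label{k2}
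\end{gather}
For \eqref{k2}, apply H\"older's inequality on a rectangle carrying most of the mass. Let $x_+(t)$
be the least $b$ with $\|u(t)\|_{L^2(x>b)}\le\epsilon$, and let $x_-(t)$ be the largest $b$ with
$\|u(t)\|_{L^2(x<b)}\le\epsilon$. By \eqref{k1}, $x_\pm=x_0+O(\lambda_1)$ and
$d:=x_+-x_-\sim\lambda_1$.

On any interval $[t',t'']$, denote chords by a bar, and let
$\Omega_t=\{x\notin[\bar x_-(t),\bar x_+(t)]\}$. By Lemma~\ref{half},
\begin{equation}\label{outside}
\|u(t)\|_{L^2(\Omega_t)}\le M^{1/2}/2,\qquad\int_{t'}^{t''}\|u(t)\|^4_{L^4(\Omega_t)}dt\le1 .
\end{equation}
The first bound and \eqref{k1} give $\lambda_1\lesssim\bar d$ on $[t',t'']$. By the second bound,
\eqref{k2} and Lemma~\ref{constancy}, there is $n_0$ such that any $n_0$ consecutive intervals
$I_k\subset[t',t'']$ contain a time $t$ with $\|u(t)\|_{L^2(\Omega_t)}\le\epsilon/2$. At that time,
$x_+\le\bar x_+-c\lambda_1$ and $x_-\ge\bar x_-$. Hence $d(t)\le q\,\bar d(t)$ for a fixed $q<1$.

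We can therefore move each endpoint inward, across at most $n_0+1$ intervals, so that the new chord
of $d$ is at most $q$ times the old one. Start from $[t_{k-n},t_{k+n}]$ and do this $j$ times,
where $j(n_0+1)<n$. Then use $\lambda_1\lesssim\bar d$ on the last interval. We obtain
$\lambda_1(t_k)\lesssim q^j\bar\lambda_1(t_k)$, with the chord taken on the original interval.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{local}]
If $M_c<\infty$, Proposition~\ref{minimal} provides an almost periodic solution $u$. With $n$ as in
Lemma~\ref{convex}, we write $t_k$ for $t_{nk}$ in this proof.

\smallskip\noindent\textbf{Step 1}: \emph{the scales vary geometrically.}
Let $\sigma_k$ be the slope of the chord of $\lambda_2$ on $[t_{k-1},t_k]$.
Lemmas~\ref{constancy} and~\ref{convex} give
\begin{equation}\label{slopes}
\sigma_{k+1}-\sigma_k\sim|\sigma_k|+|\sigma_{k+1}|\sim1/\lambda_1(t_k).
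\end{equation}
In particular, $(\sigma_k)$ is strictly increasing. If it took both signs, \eqref{slopes} would give
$|\sigma_k|\to\infty$ and $\lambda_1(t_k)\to0$ at both ends. Then $\lambda_1(t_k)$ would have a
maximum, contrary to Lemma~\ref{convex}. Reversing time if necessary, we may assume that all
$\sigma_k$ are positive. They then increase geometrically, so $\lambda_1(t_k)\to0$ as
$k\to+\infty$.

For $k\le0$, let $e_k=\lambda_2(t_k)+|t_k|\sigma_k$. For $k\le-1$, we have
$e_{k+1}=\lambda_2(t_k)+|t_k|\sigma_{k+1}$ and $\lambda_1(t_k)\lambda_2(t_k)\lesssim|t_k|$. So
\eqref{slopes} gives $e_{k+1}-e_k\sim|t_k|/\lambda_1(t_k)\sim e_{k+1}$. Hence, for some $\theta<1$,
\begin{equation}\label{geometric}
\lambda_2(t_k)+|t_k|/\lambda_1(t_k)\lesssim\theta^{|k|}\qquad(k\le0).
\end{equation}

\smallskip\noindent\textbf{Step 2}: \emph{exponential decay in $y$.}
The operator $Z=y-tD_x$ commutes with $\cL$, and
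\[
Z(u_1\bar u_2u_3)=(Zu_1)\bar u_2u_3-u_1\overline{Zu_2}\,u_3+u_1\bar u_2Zu_3 .
\]
The pseudo-conformal transform $t^{-1}e^{ixy/t}u(-1/t,z/t)$ solves the same equation. This
transformation preserves the mass and the $L^4$ norm, and turns $Z$ into $D_x$. By compactness and
\eqref{geometric}, the transform satisfies \eqref{tight} on the images of $[t_k,t_{k+1}]$,
$k\le-2$, with $N_k=\theta^{|k|}$ and $\xi_k=y_0(t_k)-t_k\xi_0(t_k)$. We apply
Corollary~\ref{cascade} backward in time, and translate $u$ in $y$ so that the limit of $\xi_k$ is
zero. It follows that
\[
b_p:=\frac1{p!}\,\sup_{k\le0}\ \theta^{-|k|p}\|Z^pu\|_{E([t_{k-1},t_k])}<\infty\qquad(p\ge0).
\]
On the last interval, $k=0$, this is persistence of regularity with respect to $Z$.

Apply $Z^p$ to the equation. Divide $[t_{k-1},t_k]$ into a bounded number of intervals where
$\|u\|_4$ is small, so as to absorb the three terms containing $Z^pu$. With $C$ independent of $p$,
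the Strichartz estimates give
\[
b_p\le C\theta^pb_p+C\sum_{\substack{p_1+p_2+p_3=p\\p_1,p_2,p_3<p}}b_{p_1}b_{p_2}b_{p_3}.
\]
The first term is absorbed for $p$ larger than some $p_0$. Thus the sums
$B_q=\sum_{p=1}^qb_p\mu^p$ satisfy $B_{q+1}\le B_{p_0}+2C(3b_0B_q^2+B_q^3)$. If $\mu$ is small,
induction gives $B_q\le2B_{p_0}$ for all $q$. Since $Z=y$ at $t=0$, we conclude that
$e^{\mu|y|}u(0)\in L^2$.

\smallskip\noindent\textbf{Step 3}: \emph{conclusion.}
Let $k\ge1$. By \eqref{outside}, the chord of $x_-$ on $[t_{-1},t_k]$ is bounded above at $t=0$,
uniformly in $k$. So its slope is bounded above, and $x_0(t_k)\le C(1+t_k)$. As
$\lambda_1(t_k)\to0$, the mass of $u(t_k)$ in $\{x>(C+1)(1+t_k)\}$ tends to zero.
Lemma~\ref{liouville} gives $u=0$, a contradiction.
\end{proof}

\subsection{An interaction Morawetz inequality}

From now on $\gamma>0$, and $u$ is an almost periodic solution of \eqref{eq}. Thus
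$\lambda_1=\lambda_2$. We put $N_k=1/\lambda_1(t_k)$ and $\zeta_k=\zeta_0(t_k)$. By
Lemma~\ref{constancy},
\[
|I_k|\sim N_k^{-2},\qquad C_1^{-1}\le N_{k+1}/N_k\le C_1 .
\]
Hypothesis \eqref{tight} holds in each of the two variables, and so do its consequences.

Let $\vartheta\ge0$ be a nonzero radial Schwartz function whose Fourier transform is supported in
the unit disc. Set $\phi=\vartheta*(1+|z|^2)^{1/2}$. Then $\nabla\phi$ is odd, it is bounded with
all its derivatives, and its Fourier transform is supported in the unit disc. Moreover,
\begin{equation}\label{phi}
\nabla^2\phi>0,\qquad\nabla^2\phi(0)=c_0\,\mathrm{Id},\qquad\nabla^2\phi(z)(z,z)\lesssim1 .
\end{equation}

Let $\tn=(\partial_y,\partial_x)$. For $w\in X(J)\cap C(J:H^\infty)$ and a positive Lipschitz
function $\omega(t)$, define $\rho=|w|^2$, $\mathbf j=\im(\bar w\tn w)$, $e=\cL w-F(w)$, and
\[
\mathbf A(t,z)=(\nabla\phi)(\omega(t)z),\qquad
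\cI(t)=\iint\mathbf A(t,z-z')\cdot\mathbf j(t,z)\rho(t,z')\,dz\,dz' .
\]
As $\mathbf A$ is odd and bounded,
\begin{equation}\label{boundary}
|\cI(t)|\lesssim\|w(t)\|_{L^2}^3\inf_{\zeta\in\R^2}\|(\nabla-i\zeta)w(t)\|_{L^2}.
\end{equation}
With $\mathbf g=\mathbf A*\rho$ and $g_0=\sum_p\mathbf A_p*\mathbf j_p$, we set
\begin{equation}\label{err}
\mathrm{Err}=\int_J\int_{\R^2}
\Big(\re\big[\bar e\,(2\mathbf g\cdot\tn w+(\tn\cdot\mathbf g)w)\big]-2g_0\im(\bar we)\Big)dz\,dt .
\end{equation}

\begin{lemma}\label{morawetz}
There are $\Lambda\ge C_1$ and $\epsilon_1>0$ with the following property. Let $J=[t',t'']$ be a
block. Suppose that, for each $I_k\subset J$,
\[
\|w-u\|_{E(I_k)}\le\epsilon_1,\qquad\omega(t_k)\le N_k/\Lambda,\qquad
\max_{I_k}\omega\le C_1\min_{I_k}\omega .
\]
Then
\[
\sum_{I_k\subset J}\omega(t_k)\lesssim
|\cI(t')|+|\cI(t'')|+\int_J\frac{\dot\omega^2}{\omega^3}\,dt+|\mathrm{Err}| .
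\]
\end{lemma}

\begin{proof}
The local conservation laws are $\partial_t\rho+\operatorname{div}\mathbf j=2\im(\bar we)$ and
\[
\partial_t\mathbf j+\operatorname{div}\Big(\re(\tn w\otimes\tn\bar w)-\tfrac14\tn^2\rho\Big)
=-\rho\,\tn a(D)\rho+\re(\bar e\,\tn w-\bar w\,\tn e).
\]
Put $H=\nabla^2\phi(\omega(z-z'))$ and $\Xi=(\tn_z+\tn_{z'})(w(z)\bar w(z'))$. For a Lipschitz
vector field $\mathbf B$, put
$\mathcal C_{\mathbf B}=-\frac12\sum_p[\mathbf B_p,\widetilde\partial_pa(D)]$. We integrate by parts
and symmetrize in $z,z'$. Apart from terms whose time integral is $\mathrm{Err}$, the derivative of
$\cI$ equals
\begin{equation}\label{identity}
\frac\omega2\iint H(\Xi,\bar\Xi)
+\frac{\dot\omega}2\iint H\big(z-z',\im(\bar w(z)w(z')\Xi)\big)
+\int\langle\mathcal C_{\mathbf A(\cdot-z')}\rho,\rho\rangle\,\rho(z')\,dz' .
\end{equation}
By the Cauchy--Schwarz inequality for $H$ and \eqref{phi}, the second term is bounded in absolute
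value by half of the first, plus $C\dot\omega^2/\omega^3$.

To estimate the first term, consider the functional
\[
\Phi(f)=\int_{|z'|\le1}\big\|\nabla\big(f\,\bar f(\cdot+z')\big)\big\|_{L^2}^2\,dz'\in[0,\infty].
\]
It is invariant under translations and modulations, lower semicontinuous on $L^2$, and positive
for $f\ne0$. Hence it is bounded below near any compact subset of $L^2\setminus\{0\}$. Also
$H\gtrsim\mathrm{Id}$ for $t\in I_k$ and $|z-z'|\le1/N_k$. By scaling, if $\epsilon_1$ is small,
the first term is $\gtrsim\omega N_k^2$ on $I_k$. Its integral over $I_k$ is thus at least
$c\,\omega(t_k)$, with $c$ independent of $\Lambda$.

For the third term, we use Calder\'on's theorem \cite{Ca}. It states that the commutator of a
Lipschitz function with a Fourier multiplier, homogeneous of degree one and smooth away from $0$,
is bounded on $L^2$. Thus $\|\mathcal C_{\mathbf B}\|\lesssim\|\nabla\mathbf B\|_{L^\infty}$. For
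$\mathbf B(z)=z$, the operator $\mathcal C_{\mathbf B}$ is the multiplier with symbol
$\frac12(\eta\partial_\xi+\xi\partial_\eta)a$, which is nonnegative by \eqref{sign}. To get a lower
bound, we may therefore replace $\mathbf A(\cdot-z')$ by
\[
\mathbf B(z)=\mathbf A(t,z-z')-c_0\omega z .
\]
For $t\in I_k$, let $\Delta_t$ be the disc of center $z_0(t)$ and radius $\Lambda^{1/2}/N_k$. We
always have $|\nabla\mathbf B|\lesssim\omega$, and
$|\nabla\mathbf B|\lesssim\omega\Lambda^{-1/2}$ when $z,z'\in\Delta_t$. The value of the quadratic
form of $\mathcal C_{\mathbf B}$ at $\ind_{\Delta_t}\rho$ depends only on $\mathbf B|_{\Delta_t}$,
and this restriction extends to $\R^2$ with the same Lipschitz constant. So the third term is at
least
\[
-C\omega\Big[\big(\Lambda^{-1/2}+\|\rho\|_{L^1(\Delta_t^c)}\big)\|\rho\|_{L^2}^2
+\|\rho\|_{L^2}\|\rho\|_{L^2(\Delta_t^c)}\Big].
\]
By Lemma~\ref{constancy}, the integral of the bracket over $I_k$ is uniformly small when $\Lambda$
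is large and $\epsilon_1$ is small. We conclude by integrating \eqref{identity} over $J$.
\end{proof}

The choice of $\omega$ below is a variant of Dodson's smoothing algorithm \cite{D2}.

\begin{corollary}\label{Kbound}
For every block $J=[t',t'']$ with sufficiently many intervals, there is a function $\omega$ as in
Lemma~\ref{morawetz} such that, for every $w$ as in that lemma,
\begin{equation}\label{K}
K(J)\lesssim|\cI(t')|+|\cI(t'')|+|\mathrm{Err}| .
\end{equation}
\end{corollary}

\begin{proof}
Fix a large integer $m$. We consider the indices $k$ with $t_k\in J$, and call a set of $m$
consecutive ones a window. Let $\nu_k$ be the maximum, over the windows containing $k$, of the
minimum of $N$ on the window. Then $C_1^{-m}N_k\le\nu_k\le N_k$. Each set $\{k:\nu_k>s\}$ is a
union of windows. Counting its endpoints and integrating in $s$, we get
\[
\sum|\nu_{k+1}-\nu_k|\le\frac2m\sum\nu_k .
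\]
Suppose that $\nu_k<\nu_{k+1}$. Then the best window for $k+1$ starts at $k+1$. Shifting it one
step to the left lowers its minimum to at most $\nu_k$, so that $\nu_k=N_k$. The case
$\nu_k>\nu_{k+1}$ is symmetric. Hence $C_1^{-1}\le\nu_{k+1}/\nu_k\le C_1$, and $\nu_k\sim N_k$
whenever $\nu_{k+1}\neq\nu_k$, uniformly in $m$.

Let $\omega(t_k)=\nu_k/\Lambda$, with $\omega$ affine on each $I_k$. Since $|I_k|\sim N_k^{-2}$,
\[
\int_J\frac{\dot\omega^2}{\omega^3}\,dt\lesssim\Lambda\sum|\nu_{k+1}-\nu_k|
\lesssim\frac{\Lambda^2}m\sum_{I_k\subset J}\omega(t_k).
\]
For $m\gg\Lambda^2$, this term is absorbed in Lemma~\ref{morawetz}.
\end{proof}

\subsection{Proof of Theorem~\ref{main}}

Suppose that $M_c<\infty$. By Propositions~\ref{local} and~\ref{minimal}, there is an almost
periodic solution. We first simplify its scales, as in \cite{KTV}. Given integers $k_n$, normalize
$u$ at the times $t_{k_n}$. By stability, Lemma~\ref{constancy} and a diagonal argument, a
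subsequence converges to an almost periodic solution with scales $\lim_nN_{k_n+j}/N_{k_n}$,
$j\in\mathbb Z$.

Suppose that for each $n$ there is $k_n$ with $N_{k_n+j}\le2N_{k_n}$ for $|j|\le n$. Then the
limit has bounded scales. Otherwise, there is $n$ such that the numbers
$\mu_i=\max\{N_k:in\le k<(i+1)n\}$ satisfy $\max(\mu_{i-1},\mu_{i+1})>2\mu_i$ for all $i$. By
symmetry in time, assume that $\mu_{-1}>2\mu_0$. By induction, $\mu_{i-1}>2\mu_i$ for all $i\le0$,
and we take a limit along indices tending to $-\infty$. After a dilation, we are left with the
three cases below.

\smallskip\noindent\textbf{Case 1}: \emph{$N_{k+j}\lesssim\theta^jN_k$ for some $\theta<1$, all
$k\in\mathbb Z$ and all $j\ge0$.}
By Corollary~\ref{cascade} in both variables, $u$ is continuous with values in $H^\infty$. After a
Galilean transformation, $\|\nabla u(t)\|_{L^2}\lesssim N_k$ on $I_k$. Take $w=u$, and put
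\[
V_\ell(t)=\Big(\iint\min(|z-z'|,\ell)^2\rho(z)\rho(z')\,dz\,dz'\Big)^{1/2}.
\]
The continuity equation gives $|\dot V_\ell|\lesssim\|\nabla u\|_{L^2}$. As $k\to-\infty$ we have
$N_k\to\infty$, and so $V_\ell(t_k)\to0$. Hence, uniformly in $\ell$,
\[
V_\ell(t_k)\lesssim\sum_{j<k}N_j^{-1}\lesssim N_k^{-1}.
\]
On a block $J$, take for $\omega$ a sufficiently small constant. Since
$|\mathbf A(z)|\lesssim\omega|z|$, we have
\[
|\cI(t_k)|\lesssim\omega\,V_\infty(t_k)\|\nabla u(t_k)\|_{L^2}\lesssim\omega .
\]
Lemma~\ref{morawetz} then bounds the number of intervals in $J$, which is absurd.

\smallskip\noindent\textbf{Case 2}: \emph{$N_k\le1$ for all $k$, and
$\sum_{k\in\mathbb Z}N_k<\infty$.}
Corollary~\ref{cascade} applies in both time directions, and we may again take $w=u$. Then
$\mathrm{Err}=0$. By \eqref{boundary}, $\cI(t_{\pm n})\to0$ as $n\to\infty$, uniformly in $\omega$.
This contradicts \eqref{K} for $J=[t_{-n},t_n]$.

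\smallskip\noindent\textbf{Case 3}: \emph{$N_k\le1$ for all $k$, and
$\sum_{k\in\mathbb Z}N_k=\infty$.}
Choose the frame in which $\zeta_k=0$ for $k=0$. Let $J=[t_{-n},t_n]$, so that $K=K(J)\to\infty$.
Fix a large number $\Theta$, and put
\[
R=\Theta K,\qquad P=P_{\le R}P^y_{\le R},\qquad w=Pu,
\]
where the superscript indicates projections in the variable $y$. Below, $o(1)$ refers to
$n\to\infty$ with $\Theta$ fixed. By \eqref{drift}, $|\zeta_k|\le CK\le R/2$ on $J$. Since
$N_k\le1$, \eqref{unit} gives $\|w-u\|_{E(I_k)}=o(1)$ uniformly for $I_k\subset J$. So
Corollary~\ref{Kbound} applies. By \eqref{tight} and \eqref{boundary}, $\cI(t_{\pm n})=o(K)$.

It remains to estimate $\mathrm{Err}$. Let $r=2^{-10}R$. We iterate \eqref{recursion} with
$\delta=1/8$, and use that $\|P_{>R'}u(0)\|_{L^2}\to0$ as $R'\to\infty$. This shows that $J$ is
$(r,\epsilon)$-good, in each variable, with
\[
\epsilon\lesssim\Theta^{-1}+o(1).
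\]
The functions $\mathbf g$, $\tn\cdot\mathbf g$ and $g_0/R$ in \eqref{err} are bounded. Their Fourier
transforms are supported in the unit disc, because $\omega\le1$. The functions $w$ and $\nabla w/R$
are averages. Hence $|\mathrm{Err}|$ is bounded by a finite sum of terms
\[
CR\,\Big|\int_J\int_{\R^2}g\,\bar f\,\big(PF(u)-F(Pu)\big)\,dz\,dt\Big|,
\]
where $f$ is an average, $|g|\le1$, and the frequencies of $g$ lie in the unit disc. In the
trilinear expression $PF(u)-F(Pu)$, decompose each copy of $u$ as
\[
u=P_{>R/8}u+P_{\le R/8}P^y_{>R/8}u+P_{\le R/8}P^y_{\le R/8}u .
\]
The term which contains only the last piece vanishes. Every other term has a factor with
$|\xi|\ge128r$ or $|\eta|\ge128r$. We write the outer operator $P$ as an integral of translations,
and apply Lemma~\ref{quad}(ii) in the appropriate variable. This gives
\[
|\mathrm{Err}|\lesssim R\epsilon^2\lesssim K/\Theta+o(K).
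\]
Thus \eqref{K} becomes $K\lesssim K/\Theta+o(K)$, with a constant independent of $\Theta$. This is
false when $\Theta$, and then $n$, are large.

\smallskip
All three cases are impossible. Hence $M_c=\infty$, and Theorem~\ref{main} follows. \qed

\section{Final comments}\label{sec:final}

Theorem~\ref{main} shows that, at the leading order of the modulation expansion, the envelope of a
packet of gravity waves does not collapse and eventually disperses. It does not settle the question
of \cite{MPS} for the Dysthe equation itself. That equation also has broad-band profiles, governed
by its third-order part, for which we know no monotone quantity.

Two questions about \eqref{DS} remain. For $\gamma<0$, one would like to know whether blow-up
occurs only at the integrable coefficients, a question explored numerically in \cite{KS}. For
$\gamma>0$, our argument gives no estimate of the function $C$ in Theorem~\ref{main}.

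\end{document}
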